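\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\bX}{\overline X}
\newcommand{\bY}{\overline Y}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Seg}{Seg}

\title{Minimum Dijoin and Planar Feedback Arc Set\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reduce the minimum-weight dijoin problem on a digraph with $n$ vertices and
$m$ arcs, deterministically, to minimum-cost flow problems of total size
$m^{1+o(1)}$. When the weights are polynomially bounded integers, the resulting
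algorithm takes $m^{1+o(1)}$ time, compared with Gabow's
$\tO(nm\min\{m^{1/2},n^{2/3}\})$ from 1993. By duality, a minimum-weight feedback
arc set of a planar digraph can be found in $n^{1+o(1)}$ time, down from
$\tO(n^{5/2})$.

We start from an idea in the directed minimum cut algorithm of Fleischmann, Li,
Saranurak, and Wang. A flow relaxation protects only the cuts that the current
solution enters exactly once, and the point halfway to the relaxed solution is
then feasible. For dijoins, this midpoint need not split into two integral
solutions. We round it recursively, one small block at a time. To solve the
relaxation, we build a near-linear-size network that represents all pairs of
vertices joined by two arc-disjoint paths in a strongly connected digraph.
\end{abstract}

\paragraph{AI disclosure.}
The results and the text of this paper were produced by Claude, an AI model made
by Anthropic.

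\section{Introduction}

A \emph{dicut} of a weakly connected digraph consists of the arcs leaving a
nonempty proper vertex set that no arc enters. A \emph{dijoin} is a set of arcs
that meets every dicut. Equivalently, adding a reversed copy of each of its arcs
makes the digraph strongly connected. The Lucchesi--Younger theorem~\cite{LY78}
says that the minimum size of a dijoin equals the maximum number of disjoint
dicuts. Finding a minimum-weight dijoin is one of the problems from which the
theory of submodular flows grew~\cite{EG77}.

Lucchesi~\cite{Luc76}, Karzanov~\cite{Kar79}, and Frank~\cite{Fra81} gave the
first polynomial-time algorithms. Gabow~\cite{Gab95} obtained $O(n^2m)$ time, or
$O(n^{\omega+1})$ with fast matrix multiplication, and
Shepherd--Vetta~\cite{SV05} gave a simpler $O(n^2m)$ algorithm. For integral
weights at most $W$, Gabow's scaling algorithm~\cite{Gab93} takes
$O(nm\min\{m^{1/2},n^{2/3}\}\log(nW))$ time. To our knowledge, these bounds have
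not been improved. Almost-linear time has since been reached for minimum-cost
flow~\cite{BCK23}, for directed minimum cut~\cite{FLSW26}, and for packing a
small number of arborescences at minimum cost~\cite{Zho26}. The last two problems
can be solved by studying connectivity from a root in one direction at a time. A
dijoin has to provide both directions with the same arcs.

We bring the dijoin problem down to almost-linear time. The input is a weakly
connected digraph $G$ with $n$ vertices, $m$ arcs, and nonnegative integral
weights bounded by $\poly(m)$. We write $\tO$ to suppress powers of $\log m$.

\begin{theorem}\label{thm:main}
A minimum-weight dijoin can be found deterministically by minimum-cost flow
computations on graphs of total size $m\cdot2^{O(\sqrt{\log m\log\log m})}$, plus
additional time of the same order. All capacities and costs in these computations
are integers bounded by $\poly(m)$.
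\end{theorem}

With the flow algorithm of~\cite{BCK23}, this gives a deterministic
$m^{1+o(1)}$-time algorithm.

The feedback arc sets of a connected plane digraph are the dijoins of its dual.
Hence a \emph{minimum-weight feedback arc set of a planar digraph} can be found
in $n^{1+o(1)}$ time, where the previous bounds were $O(n^3)$~\cite{Gab95} and
$O(n^{5/2}\log(nW))$~\cite{Gab93}. The Lucchesi--Younger theorem then gives the
maximum \emph{number} of arc-disjoint directed cycles in a planar digraph, though
we do not construct the cycles. Our proof also finds, in $m^{1+o(1)}$ time, a
\emph{minimum-cost strongly connected orientation} of an undirected or mixed
graph in which each edge has a cost for each direction.

The key idea comes from Fleischmann, Li, Saranurak, and Wang~\cite{FLSW26}:
enforce only the cuts that are currently entered once, and move halfway.
Section~\ref{sec:iterate} adapts this idea to strong connectivity and derives
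Theorem~\ref{thm:main} from two lemmas. Section~\ref{sec:implement} proves both
lemmas from one network construction, which is given in
Section~\ref{sec:network}.

\section{Dijoin via Iterative Reorientation}\label{sec:iterate}

\paragraph{Strong reorientation.}
An \emph{instance} $(D,F,c)$ consists of a strongly connected digraph $D=(V,A)$,
a set $F\subseteq A$ of \emph{free} arcs, and costs $c:F\to\mathbb Z$. Parallel
arcs are allowed and loops are discarded. Let $D_Q$ be $D$ with the arcs of $Q$
reversed. A set $Q\subseteq F$ is \emph{valid} if $D_Q$ is strongly connected. To
\emph{solve} the instance is to find a valid set of minimum cost.

For the dijoin problem, let $D$ consist of $G$ and a free reversed copy of every
arc, whose cost is minus the weight of that arc. Then $Q$ is valid exactly when
the arcs whose copies lie outside $Q$ form a dijoin. For the orientation problem,
let $D$ be any strongly connected orientation, which can be found in linear
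time~\cite{CGT85}, and let $c$ be the cost of changing direction.

The empty set is valid, so the optimum is $-\Delta$ for an integer $\Delta\ge0$,
the \emph{gap}. To \emph{apply} a valid set $Q$, replace $D$ by $D_Q$ and negate
the costs on $Q$. This gives an equivalent instance with gap $\Delta+c(Q)$.

\paragraph{Fractional reorientations.}
A \emph{cut} is a nonempty set $S\subsetneq V$, and $\rho_D(S)$ is the number of
arcs entering it. For an arc $a=(p,q)$, put
$\partial a=\one_p-\one_q\in\mathbb Z^V$. Extend $\partial$ linearly to vectors
and sets of arcs. Writing $z(S)=\sum_{v\in S}z(v)$, we have
\[
  \rho_{D_Q}(S)=\rho_D(S)+\partial Q(S).
\]
A vector $z\in\mathbb R^V$ with $z(V)=0$ is \emph{feasible} for $D$ if
$\rho_D(S)+z(S)\ge1$ for every cut $S$. Thus $Q$ is valid if and only if
$\partial Q$ is feasible. The next statement is the Edmonds--Giles theorem for
the crossing submodular function $\rho_D-1$.

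\begin{theorem}[Integrality, \cite{EG77}]\label{thm:integral}
Let $F$ be any set of arcs on $V$, not necessarily arcs of $D$. All vertices of
the polytope $\{x\in[0,1]^F:\partial x\text{ is feasible for }D\}$ are integral.
\end{theorem}

\paragraph{Previous approach: Augmenting in the exchange graph.}
A cut is \emph{tight} if $\rho_D(S)=1$. Write $u\Rightarrow v$ if every tight cut
containing $v$ also contains $u$. This relation is reflexive and transitive. By
Menger's theorem, it holds exactly when $u$ reaches $v$ after the deletion of any
single arc. The classical algorithms~\cite{Fra81,Gab93,Gab95,SV05} search for
augmenting paths or cycles made of free arcs and such pairs. They need
polynomially many rounds, and each round may involve $\Theta(n^2)$ pairs.

\paragraph{Our approach: Half steps, rounded in blocks.}
Call a vector $z$ with $z(V)=0$ \emph{safe} for $D$ if $z(S)\ge0$ for every tight
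cut $S$. Feasible vectors are safe. In the other direction, if $R\subseteq A$ and
$\partial R$ is safe, then
\begin{equation}\label{eq:half}
  \rho_D(S)+\rho_{D_R}(S)\ge2\qquad\text{for every cut }S.
\end{equation}
Indeed, both terms are at least $1$ when $S$ is tight, and the first is at least
$2$ otherwise. So $\frac12\partial R$ is feasible. This is the argument by
which~\cite{FLSW26} obtain rooted connectivity two from an arborescence and a
flow, with $D$ in the place of their arborescence. If $R$ is the cheapest subset
of $F$ with $\partial R$ safe, then $c(R)\le-\Delta$. The half step
$\frac12\one_R$ therefore closes at least half of the gap.

In~\cite{FLSW26}, the half step is rounded by splitting it into two
arborescences. Here the half step need not be the average of two valid sets, by
Schrijver's counterexample to the Edmonds--Giles conjecture~\cite{Sch80}. We
round only a $1/K$ fraction of it, and show that this closes an $\Omega(1/K)$
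fraction of the gap.

\begin{lemma}[Gap Contraction]\label{lem:contract}
Given an instance $(D,F,c)$ with gap $\Delta$ and an integer $K\ge2$, we can find
a valid set of cost at most $-\Delta/(24K)$ by solving at most one instance
$(D,B,c')$, where $B\subseteq F$, $|B|\le\lceil|F|/K\rceil$, and
$\|c'\|_\infty=O(|A|^2)$. The remaining work is $O(1)$ minimum-cost flows of size
$\tO(|A|)$ and $\tO(|A|)$ time.
\end{lemma}

The new instance has few free arcs, but its digraph is as large as before. The
second lemma shrinks the digraph.

\begin{lemma}[Sparsification]\label{lem:sparse}
Given an instance $(D,F,c)$ with gap $\Delta$, we can find a valid set of cost at
most $-\Delta/2$ by solving at most one instance that has at most $13|F|$ arcs
and whose free arcs are a subset of $F$ with unchanged costs. The remaining work
is one minimum-cost flow of size $\tO(|A|)$ and $\tO(|A|)$ time.
\end{lemma}

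Together, the lemmas reduce an instance to $\tO(K)$ instances that are smaller by
a factor of $K$. The resulting recurrence resembles those of recursive
preconditioning~\cite{ST14}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K=2^{\lceil\sqrt{\log m\log\log m}\rceil}$ and $h=\lceil\log_Km\rceil$. Say
that an instance has \emph{rank} $i$ if it has at most $K^i$ free arcs and at
most $13K^i$ arcs. The input has rank $h$. An instance of rank $0$ is solved
directly in constant time. All costs that arise below are bounded by $\poly(m)$,
and hence so are all gaps.

To solve an instance of rank $i\ge1$, repeatedly apply the set given by
Lemma~\ref{lem:contract}. After $O(K\log m)$ rounds, the gap is below $1$ and
therefore zero. Each round asks us to solve an instance with at most $K^{i-1}$
free arcs. We do this by $O(\log m)$ rounds of Lemma~\ref{lem:sparse}, each of
which makes at most one recursive call of rank $i-1$.

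Let $\tau_i$ bound the total size of the flow problems plus the additional time
at rank $i$. Then
\[
  \tau_i\le O(K\log^2m)\cdot\tau_{i-1}+\tO(K^{i+1}).
\]
It follows that
$\tau_h\le K^{h+1}(\log m)^{O(h)}\le mK^2(\log m)^{O(h)}
 =m\cdot2^{O(\sqrt{\log m\log\log m})}$.
\end{proof}

\section{Implementing the Gap Contraction}\label{sec:implement}

Both lemmas rely on the following construction, which we postpone to
Section~\ref{sec:network}.

\begin{lemma}[Exchange Network]\label{lem:network}
Given a strongly connected digraph $D=(V,A)$, we can build in $\tO(|A|)$ time a
digraph $N$ whose node set contains $V$, such that for all $u,v\in V$, the node
$u$ reaches $v$ in $N$ if and only if $u\Rightarrow v$.
\end{lemma}

\subsection{The Relaxation is a Flow Problem}

The next claim is a standard fact about crossing submodular systems;
see~\cite{Fuj05}. We include a proof.

\begin{claim}\label{clm:cone}
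An integral vector $z$ is safe if and only if it is a sum of vectors
$\one_u-\one_v$ with $u\Rightarrow v$.
\end{claim}

\begin{proof}
Each such vector is safe, and so is any sum of them. Conversely, let $z$ be safe.
It is enough to find an integral flow with net outflow $z$ on uncapacitated arcs
$(u,v)$ with $u\Rightarrow v$. By the max-flow min-cut theorem, such a flow
exists if $z(Z)\ge0$ for every cut $Z$ that none of these arcs enters. Fix such a
$Z$.

By submodularity, if two tight cuts intersect and their union is not $V$, then
their union and intersection are tight. So for each $u\notin Z$, the maximal
tight cuts avoiding $u$ are pairwise disjoint. They cover $Z$, because
$u\not\Rightarrow v$ for $v\in Z$. Let $S_{u,v}$ be the one containing $v$. The
distinct sets $Z_v=\bigcap_{u\notin Z}S_{u,v}$, for $v\in Z$, partition $Z$.

It remains to show $z(Z_v)\ge0$. Among the tight cuts $S_{u,v}$, repeatedly
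replace two whose complements intersect by their intersection. This intersection
is tight, since both contain $v$. We end with tight cuts $S_1,\dots,S_k$ whose
complements partition $V\setminus Z_v$. As $z(V)=0$, we get
$z(Z_v)=\sum_iz(S_i)\ge0$.
\end{proof}

Let $F$ be any set of arcs on $V$ with integral costs, and let $b$ be $0$ or of
the form $\one_s-\one_t$. The \emph{relaxation} asks for a cheapest
$R\subseteq F$ such that $\partial R+b$ is safe for $D$. By
Claim~\ref{clm:cone}, this condition says that $\partial R+b=\partial\varphi$ for
a nonnegative integral flow $\varphi$ in $N$. The relaxation is therefore one
minimum-cost flow problem. Its arcs are those of $F$, with capacity $1$, and the
reversed arcs of $N$, with cost $0$ and unlimited capacity. The required net
outflow is $-b$. Capacity $|F|+1$ can stand in for unlimited capacity without
changing the optimum.

\subsection{Sparsifying a Half Step}

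Like~\cite{FLSW26}, we combine \eqref{eq:half} with the following theorem. We use
the arborescences as a sparse certificate that the half step is feasible.

\begin{theorem}[\cite{Edm73,Tar76}]\label{thm:two}
If at least two arcs enter every nonempty vertex set avoiding $r$, then the
digraph has two arc-disjoint spanning arborescences rooted at $r$. They can be
found in near-linear time.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $R$ solve the relaxation with $b=0$, so $c(R)\le-\Delta$. If $c(R)=0$, return
$\emptyset$. Otherwise let $U$ be the set of endpoints of $R$ and fix $r\in U$.
Let $H$ be the digraph on $V$ whose arc set is the disjoint union of those of $D$
and $D_R$. By \eqref{eq:half} and Theorem~\ref{thm:two}, we can find two
arc-disjoint out-arborescences of $H$ and two arc-disjoint in-arborescences of
$H$. Also take one out-arborescence and one in-arborescence of $D$. All six are
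rooted at $r$.

Build a digraph $\widetilde D$ on $U$, starting with the free arcs $R$. For each
of the six trees and each $v\in U\setminus\{r\}$, consider the directed tree path
between $v$ and its nearest proper ancestor in $U$. Either this path is a single
arc of $R$ or the reversal of one, or it is a path of $D-R$. In the second case,
add to $\widetilde D$ a non-free arc from its first vertex to its last. Then
$\widetilde D$ has at most $|R|+6|U|\le13|R|$ arcs. It is strongly connected,
because of the two trees of $D$.

We check that $\frac12\partial R$ is feasible for $\widetilde D$. For a cut $S$
of $\widetilde D$, the value $\rho_{\widetilde D}(S)+\frac12\partial R(S)$ is the
number of non-free arcs entering $S$ plus half the number of arcs of $R$ crossing
$S$ in either direction. Suppose no non-free arc enters $S$. If $r\notin S$, the
two out-arborescences of $H$ enter $S$ through two different members of $R$, each
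used in one of its directions. If $r\in S$, the two in-arborescences do.

By Theorem~\ref{thm:integral}, a solution $Q$ of $(\widetilde D,R,c)$ has cost at
most $c(R)/2\le-\Delta/2$. The vertices of $U$ reach one another in $D_Q$, since
non-free arcs of $\widetilde D$ stand for paths in $D-R$. Every other vertex
reaches $U$ and is reached from $U$ in $D-R$, since $D$ is strongly connected. So
$Q$ is valid in $D$.
\end{proof}

\subsection{Moving One Unit of Indegree}

Call $Q\subseteq F$ \emph{$b$-valid} if $\partial Q+b$ is feasible for $D$. The
following lemma is one step of the successive shortest path method for submodular
flows~\cite{Fuj05}. We prove it in the form we need.

\begin{lemma}[Shift]\label{lem:shift}
Let $\{b,b'\}=\{0,\one_s-\one_t\}$, and suppose that $F$ has a $b'$-valid subset.
Given a cheapest $b$-valid set $Q\subseteq F$, we can find a cheapest $b'$-valid
subset of $F$ with one minimum-cost flow of size $\tO(|A|)$ and $\tO(|A|)$ time.
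\end{lemma}

\begin{proof}
If $b=0$, let $D'=D_Q$. Otherwise every cut containing $t$ but not $s$ has
$\rho_{D_Q}\ge2$, so $D_Q$ has a path from $s$ to $t$. Obtain $D'$ by reversing
that path. In both cases $\rho_{D'}(S)=\rho_{D_Q}(S)+b(S)\ge1$ for all cuts $S$,
so $D'$ is strongly connected.

Orient $F$ as in $D_Q$ and negate the costs on $Q$. For $P\subseteq F$, the cost
$c(P)$ is now the change in cost from $Q$ to $Q\triangle P$. Moreover,
$Q\triangle P$ is $b$-valid exactly when $\partial P$ is feasible for $D'$, and
$b'$-valid exactly when $\partial P+b'-b$ is feasible for $D'$.

Find a cheapest $P$ such that $\partial P+b'-b$ is safe for $D'$, with $|P|$
minimum among the cheapest. This is the relaxation with costs $(|F|+1)c(a)+1$.
Since feasible vectors are safe, it suffices to show that $Q\triangle P$ is
$b'$-valid.

Add an arc $a^*$ with $\partial a^*=b'-b$. A small positive multiple of a safe
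vector is feasible. So for small $\theta>0$, Theorem~\ref{thm:integral} writes
$\theta\one_{P\cup\{a^*\}}$ as a convex combination of subsets of $P\cup\{a^*\}$
whose images under $\partial$ are feasible for $D'$. Give $a^*$ cost zero. The
subsets without $a^*$ have nonnegative cost, by the optimality of $Q$. The
subsets with $a^*$ have total coefficient $\theta$. Hence one of them, say
$P'\cup\{a^*\}$, has $c(P')\le c(P)$. Since $P'\subseteq P$, the choice of $P$
forces $P'=P$.
\end{proof}

\subsection{Rounding One Block}

The relaxed solution decomposes into cycles. If they are all short, we can group
them and solve the most profitable group. A long cycle has to be cut, which
leaves one unit of indegree in the wrong place. We use dual potentials to make
every arc of the cycle contribute a nonnegative gain. The unit can then be moved
back at a loss of at most half the gain.

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
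Let $R$ and $\varphi$ solve the relaxation with $b=0$. If $c(R)=0$, return
$\emptyset$.

\emph{Step 1: Gains.}
The residual graph of the optimal flow has no negative cycle. Add a source with a
zero-cost arc to every node, and let $-\pi$ be the distance from this
source.\footnote{One more flow computation gives these distances. Send one unit
from the source to every node at minimum cost, without capacities. Every arc that
carries flow lies on a shortest walk, so a search along these arcs determines all
distances.} The triangle inequality gives two properties.
\begin{enumerate}[label=(\alph*)]
\item If $u\Rightarrow v$, then $\pi(u)\ge\pi(v)$. Equality holds if $u$ reaches
  $v$ in the support of $\varphi$.
\item For $a=(p,q)\in R$, the \emph{gain} $\gamma(a)=\pi(p)-\pi(q)-c(a)$ is
  nonnegative.
\end{enumerate}
By (a) and Claim~\ref{clm:cone}, every safe integral vector $z$ has
$\langle\pi,z\rangle\ge0$. Call it \emph{level} if equality holds. If
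$Q\subseteq R$ and $\partial Q$ is level, then $c(Q)=-\gamma(Q)$. The vector
$\partial R=\partial\varphi$ is level by (a), so $\gamma(R)=-c(R)\ge\Delta$.

To keep the numbers small, let $\hat\pi(v)\in\{1,\dots,|V|\}$ be the rank of
$\pi(v)$ among the distinct values of $\pi$ on $V$. Property (a) also holds for
$\hat\pi$, and by Claim~\ref{clm:cone} it defines the same level vectors. Let
$\hat\gamma(a)=\lfloor2|R|\gamma(a)/\gamma(R)\rfloor$, so that
$|R|\le\hat\gamma(R)\le2|R|$. It now suffices to find a valid $Q\subseteq R$ such
that
\begin{equation}\label{eq:goal}
  \partial Q\text{ is level}\qquad\text{and}\qquad\hat\gamma(Q)\ge|R|/(12K),
\end{equation}
because then
$-c(Q)=\gamma(Q)\ge\hat\gamma(Q)\gamma(R)/(2|R|)\ge\Delta/(24K)$.

For $T\subseteq R$, define costs on the arcs $a=(p,q)\in R$ by
\[
  c_T(a)=(2|R|+1)\bigl(\hat\pi(p)-\hat\pi(q)\bigr)-\hat\gamma(a)\one_T(a).
\]
They are bounded by $O(|A|^2)$. For fixed $b$, the cost $c_T(Q)$ differs by a
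constant from $(2|R|+1)\langle\hat\pi,\partial Q+b\rangle-\hat\gamma(Q\cap T)$.
This has the following consequence.
\begin{itemize}
\item[($*$)] Consider the $b$-valid subsets $Q$ of a given part of $R$, and
  suppose $\partial Q+b$ is level for at least one of them. Then the
  $c_T$-cheapest ones are exactly those that maximize $\hat\gamma(Q\cap T)$
  subject to $\partial Q+b$ being level.
\end{itemize}

\emph{Step 2: Choosing a block.}
Since $\partial\varphi=\partial R$, a path decomposition of $\varphi$ matches the
tails of the arcs of $R$ to their heads, possibly by trivial paths. We need only
the endpoints of the paths, which dynamic trees~\cite{ST83} provide in $\tO(|A|)$
time. The matching partitions $R$ into cyclic sequences
$(p_1,q_1),\dots,(p_\ell,q_\ell)$ with
\[
  p_{i+1}\Rightarrow q_i\quad\text{and}\quad\pi(p_{i+1})=\pi(q_i)
  \qquad\text{(indices modulo $\ell$).}
\]
List these sequences one after another, and cut the list into at most $K$
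intervals of length at most $\lceil|F|/K\rceil$. An interval contains at most two
incomplete sequences. If it contains two, split it between them. Among the at
most $2K$ resulting blocks, choose a block $B$ with $\hat\gamma(B)\ge|R|/(2K)$.

If $B$ has an incomplete sequence $(p_i,q_i),\dots,(p_j,q_j)$, let
$b=\one_{q_j}-\one_{p_i}$. Otherwise let $b=0$. Then $z=\partial B+b$ is a sum of
vectors $\one_{p_{l+1}}-\one_{q_l}$, so it is safe and level. Also
$z(S)\ge-\rho_D(S)-1$ for every cut $S$. If $S$ is not tight, this gives
$\rho_D(S)+z(S)/3\ge(2\rho_D(S)-1)/3\ge1$. Thus $z/3$ is feasible.

\emph{Step 3: Rounding the block.}
Apply Theorem~\ref{thm:integral} to the point with value $\frac13$ on $B$ and, if
$b\ne0$, on one extra arc $(q_j,p_i)$. It is a convex combination of integral
points whose images under $\partial$ are feasible. These images have nonnegative
inner product with $\pi$, and the average is zero, so they are all level. Hence
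there are $Q^*\subseteq B$ and $b^*\in\{0,b\}$ such that $\partial Q^*+b^*$ is
feasible and level, and $\hat\gamma(Q^*)\ge\hat\gamma(B)/3$.

Solve the instance $(D,B,c_B)$, and call the solution $Q_0$. Statement $(*)$
applies because of the empty set, so $\partial Q_0$ is level. If
$\hat\gamma(Q_0)\ge\hat\gamma(B)/3$, then $Q_0$ satisfies \eqref{eq:goal} and we
return it. Otherwise $b^*=b\ne0$. Lemma~\ref{lem:shift} turns $Q_0$ into a
$c_B$-cheapest $b$-valid set $Q_1\subseteq B$. By $(*)$, the vector
$\partial Q_1+b$ is level and $\hat\gamma(Q_1)\ge\hat\gamma(B)/3$.

\emph{Step 4: Moving the unit back.}
Now let all of $R$ be free, and use the costs $c_{Q_1}$. By $(*)$, the set $Q_1$
is a cheapest $b$-valid subset of $R$, since no set $Q$ has
$\hat\gamma(Q\cap Q_1)>\hat\gamma(Q_1)$. Lemma~\ref{lem:shift} turns it into a
cheapest valid set $Q_2\subseteq R$.

By \eqref{eq:half} and Theorem~\ref{thm:integral}, the point $\frac12\one_R$ is a
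convex combination of valid sets $Q$. As in Step 3, all of them have $\partial Q$
level. One of them has $\hat\gamma(Q\cap Q_1)\ge\hat\gamma(Q_1)/2$. By $(*)$, the
vector $\partial Q_2$ is level and
\[
  \hat\gamma(Q_2)\ge\hat\gamma(Q_2\cap Q_1)\ge\hat\gamma(B)/6\ge|R|/(12K).
\]
So $Q_2$ satisfies \eqref{eq:goal}.
\end{proof}

\section{Exchange Network Subroutine}\label{sec:network}

It remains to prove Lemma~\ref{lem:network}. The network of~\cite{FLSW26}
compresses paths in one tree. Ours has to combine two trees, namely the dominator
trees of $D$ and of its reversal. Georgiadis et al.~\cite{GGIPU17} use these two
trees to compute the relation $\Rightarrow$ explicitly by matrix multiplication,
and criterion \eqref{eq:criterion} below follows their approach. It expresses
$\Rightarrow$ as an \emph{intersection} of two reachability relations. Our task
is to express it as a \emph{union} of relations that have small networks.

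We first treat three types of pairs directly. We then define a graph of
\emph{links} that captures all remaining pairs, and finally compress it. The
compression uses the standard range-tree decomposition~\cite{Ben80}.

\begin{claim}\label{clm:range}
Let $I$ and $J$ be sets of $M$ items in total, each with $O(1)$ integer labels.
Let a relation between $I$ and $J$ be given by a fixed Boolean formula in
comparisons between a label of the first item and a label of the second. In
$M\log^{O(1)}M$ time, we can write the relation as a union of nonempty products
$I_k\times J_k$ with $\sum_k(|I_k|+|J_k|)\le M\log^{O(1)}M$.
\end{claim}

\begin{proof}
For one comparison, sort the items and split recursively at the median. Each item
lies in $O(\log M)$ products. For a conjunction, repeat this inside each product
with the next comparison. For a general formula, use its disjunctive normal form.
\end{proof}

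A product $I_k\times J_k$ is represented by a new node with arcs from $I_k$ and
to $J_k$.

\subsection{Dominators}

Fix a root $r\in V$. We refer to vertices and arcs together as \emph{elements}. A
walk alternates between vertices and arcs, and may start and end with either. For
an arc $e$, define the sets of elements
\begin{align*}
  X_e&=\{x:\text{every walk from $r$ to $x$ contains }e\},\\
  Y_e&=\{x:\text{every walk from $x$ to $r$ contains }e\}.
\end{align*}
Both contain $e$. The following facts are standard or immediate. Each has a
\emph{mirror image}, obtained by reversing all arcs and exchanging $X$ with $Y$.
We cite a fact and its mirror image by the same name.
\begin{enumerate}[label=(D\arabic*)]
\item A walk can enter $X_e$ only at $e$. The tail of $e$ is outside $X_e$, and
  $e$ reaches every element of $X_e$ inside $X_e$. If a vertex is in $X_e$, so
  are its outgoing arcs.
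\item The sets $X_e$ are distinct and form a laminar family, and $f\in X_e$ if
  and only if $X_f\subseteq X_e$.
\item A walk in $D-e$ that ends in $X_e$ lies in $X_e\setminus\{e\}$. Hence it
  avoids every arc $g$ with $X_g\supseteq X_e$.
\item If $x\notin Y_g$ and $y\notin X_g$, then $x$ reaches $y$ in $D-g$, through
  $r$.
\end{enumerate}
After subdividing every arc, the sets $X_e$ are subtrees of the dominator tree,
which can be computed in near-linear time~\cite{LT79}. They are intervals in its
preorder, and the smallest one containing two given elements is found by a lowest
common ancestor query. The same holds for the sets $Y_e$ in a second tree.
Membership in any of these sets is thus a formula of the kind allowed in
Claim~\ref{clm:range}.

Add a symbol $\bot$, with $X_\bot=Y_\bot=V\cup A$ and $D-\bot=D$. For a vertex
$v$, let $e_v\in A\cup\{\bot\}$ have the smallest set $X_{e_v}$ containing $v$.
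Likewise, let $f_u$ have the smallest set $Y_{f_u}$ containing $u$. Let $\Out(u)$
be the set of vertices that $u$ reaches in $D-f_u$, and let $\In(v)$ be the set
of vertices that reach $v$ in $D-e_v$. By (D3) and (D4),
\begin{equation}\label{eq:criterion}
  u\Rightarrow v\quad\Longleftrightarrow\quad v\in\Out(u)\text{ and }u\in\In(v).
\end{equation}

\subsection{Three Direct Cases: Warmup}

For a pair $(u,v)$ of vertices, write $e=e_v$ and $f=f_u$. We distinguish three
types of pairs.
\begin{description}
\item[Type 1:] $v\in\Out(u)\subseteq X_e$.
\item[Type 2:] $u\in\In(v)\subseteq Y_f$.
\item[Type 3:] $\Out(u)\not\subseteq X_e$, $\In(v)\not\subseteq Y_f$, $e\ne f$,
  $f\in X_e$, and $e\in Y_f$.
\end{description}

\begin{claim}\label{clm:types}
Every pair of these types satisfies $u\Rightarrow v$. In $\tO(|A|)$ time we can
build a network containing $V$ in which the paths between distinct vertices of
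$V$, with no internal node in $V$, connect exactly the pairs of these types.
\end{claim}

\begin{proof}
For Type 1, a path from $u$ to $v$ in $D-f$ has all its vertices in $X_e$. It
avoids $e$ by (D1), so \eqref{eq:criterion} applies. Type 2 is the mirror image.

For Type 3, take $x\in\Out(u)\setminus X_e$. A shortest walk from $x$ to
$f\in X_e$ passes through $e$, so $u$ reaches $e$ in $D-f$. Since
$X_f\subsetneq X_e$, we have $v\notin X_f$. So some walk from $r$ to $v$ avoids
$f$, and this walk passes through $e$. Hence $v\in\Out(u)$. The mirror argument
gives $u\in\In(v)$.

We now build the networks. Let $N_0$ connect a vertex $p$ to the head of an arc
$g$ whenever $p\notin Y_g$ and some arc with tail $p$ lies in $Y_g$. By
Claim~\ref{clm:range}, this takes $\tO(|A|)$ nodes and arcs. We show that the
vertices reachable from $u$ in $N_0$ are exactly $\Out(u)$.

Suppose $p\in\Out(u)\subseteq Y_{f_u}$ and $p\notin Y_g$. Then $f_u\notin Y_g$ by
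(D2), so the walk from $p$ through $Y_g$ to the head of $g$ avoids $f_u$.
Conversely, take a path from $u$ in $D-f_u$ with last arc $g$. By (D3),
$u\notin Y_g$. The last vertex before $g$ that lies outside $Y_g$ is connected to
the head of $g$, and we finish by induction on the length of the path.

Label each node $x$ of $N_0$ by the $\lambda(x)\in A\cup\{\bot\}$ for which
$X_{\lambda(x)}$ is the smallest set containing all vertices reachable from $x$.
The labels can be computed over the strong components of $N_0$ in reverse
topological order. Along any path, the sets $X_{\lambda(x)}$ can only shrink, and
$X_{\lambda(v)}\supseteq X_{e_v}$ for $v\in V$. So $(u,v)$ has Type 1 exactly
when $\lambda(v)=e_v$ and $u$ reaches $v$ along a path of constant label.

For Type 1, take a disjoint copy of $N_0$ and delete the arcs whose ends have
different labels. Add an arc from each $u\in V$ to its copy, and an arc from the
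copy of $v$ to $v$ whenever $\lambda(v)=e_v$. Type 2 is the mirror image.
Finally, $\Out(u)\subseteq X_e$ is equivalent to $X_{\lambda(u)}\subseteq X_e$,
and similarly for $\In(v)$. Thus Claim~\ref{clm:range} applies directly to
Type 3.
\end{proof}

\subsection{The Link Graph}

Two arcs belong to the same \emph{class} if they lie on exactly the same closed
walks through $r$. These classes are close to the chains of common bridges
in~\cite{GIP20}. An element lies in $X_e\cup Y_e$ exactly when every closed walk
through $r$ that contains it also contains $e$. Together with (D2), this shows
that distinct arcs $e,f$ are in the same class if and only if $f\in X_e$ and
$e\in Y_f$, or the same holds with $e$ and $f$ exchanged. So a class $C$ can be
ordered as $e_1,\dots,e_k$ with
\[
  X_{e_1}\supsetneq\dots\supsetneq X_{e_k}\qquad\text{and}\qquad
  Y_{e_1}\subsetneq\dots\subsetneq Y_{e_k}.
\]
We call $e_1$ and $e_k$ the \emph{end arcs} of $C$. For $e\in C$, put
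$\bX_e=X_{e_1}$ and $\bY_e=Y_{e_k}$. For a vertex $v$, put
$\bX_v=\bY_v=\emptyset$. We need three properties.
\begin{enumerate}[label=(C\arabic*)]
\item The set $Z_C=X_e\cup Y_e$ is the same for all $e\in C$.
\item If an arc $g$ lies in $Z_C\setminus C$, then $X_g\cup Y_g$ contains no arc
  of $C$.
\item If $x,y$ are arcs and $y\in\bX_x$, then $\bX_y\subseteq\bX_x$.
\end{enumerate}
The first two follow from the description by closed walks. For (C3), the sets
$\bX_x$ and $\bX_y$ intersect, so they are nested. If $\bX_x\subsetneq\bX_y$,
then the first arc of the class of $x$ contradicts (C2) for the class of $y$.

By (C2), consecutive members of a class are parent and child in the laminar
family $\{X_e\}$. We can therefore find all classes by comparing each arc with
its parent.

The \emph{link graph} has a node for every vertex and every end arc. An arc $a$
\emph{feeds} an end arc $y$ if $a\in Y_y$ and the tail of $a$ is outside $\bY_y$.
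With $p,q$ ranging over vertices and $x,y$ over end arcs, the links are:
\begin{enumerate}[label=(L\arabic*)]
\item $p\to y$, if some arc with tail $p$ feeds $y$;
\item $x\to q$, if some arc of $X_x$ has head $q$, and $q\notin\bX_x$;
\item $x\to y$, if some arc of $X_x$ feeds $y$, and $y\notin\bX_x$;
\item $x\to y$, if $x$ and $y$ lie in the same class $C$, and $x$ reaches $y$ in
  $D-g$ for every arc $g\notin C$.
\end{enumerate}
We allow $x=y$ in (L4). A useful sufficient condition is the following.
\begin{equation}\label{eq:inside}
  \text{If $x,y$ are end arcs of $C$ and $x$ reaches $y$ inside $Z_C$,
  then $x\to y$ is a link.}
\end{equation}
Indeed, that walk avoids every $g\notin Z_C$, and (C2) and (D4) handle
$g\in Z_C\setminus C$.

\subsection{Link Paths are Correct}

\begin{claim}\label{clm:sound}
If a vertex $u$ reaches a vertex $v$ in the link graph, then $u\Rightarrow v$.
\end{claim}

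\begin{proof}
We show that every node $y$ reachable from $u$ has two properties, where the
class of a vertex is taken to be empty:
\begin{enumerate}[label=(\alph*)]
\item $u\notin\bY_y$;
\item $u$ reaches $y$ in $D-g$ for every arc $g$ outside the class of $y$.
\end{enumerate}
Both hold for $y=u$, and both are preserved by links (L4). Consider any other
link $x\to y$, and assume that they hold for $x$. Note that $y\notin\bX_x$.

Property (a) is trivial if $y$ is a vertex. Otherwise let $g$ be the last arc of
the class of $y$, and let $p\notin Y_g$ be the tail of the arc that feeds $y$. By
(C3), $g\notin\bX_x$. So $u$ reaches $x$ in $D-g$. For (L1), $x=p$. For (L3), we
continue inside $X_x$ to the feeding arc, and the resulting walk passes through
$p$. In both cases $u$ reaches $p$, and hence $r$, in $D-g$. This proves (a).

For (b), the link provides a walk from $x$ to $y$ whose arcs lie in
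$\bX_x\cup\bY_y$. If $g$ is outside this set, append that walk to a walk from $u$
to $x$ in $D-g$. Otherwise we show $u\notin Y_g$ and $y\notin X_g$, and apply
(D4).
\begin{itemize}
\item Suppose $g\in\bX_x$. Then $X_g\subseteq\bX_x$, so $y\notin X_g$. If $g$ is
  in the class of $x$, then $u\notin Y_g$ by (a) for $x$. If not, then $u$
  reaches $x$ in $D-g$ and $x\notin Y_g$ by (C2), so again $u\notin Y_g$.
\item Suppose $g\in\bY_y$. Then $Y_g\subseteq\bY_y$, so $u\notin Y_g$ by (a) for
  $y$. Also $y\notin X_g$ by (C2).
\end{itemize}
For $y=v$, property (b) says that $u\Rightarrow v$.
\end{proof}

\subsection{Link Paths Exist}

\begin{claim}\label{clm:path}
Let $u\Rightarrow v$ with $u\ne v$, and suppose $(u,v)$ has none of Types 1--3.
Then $D$ has a path $P$ from $u$ to $v$ such that $u\notin\bY_g$ and
$v\notin\bX_g$ for every arc $g$ of $P$.
\end{claim}

\begin{proof}
Let $e=e_v$ and $f=f_u$. By \eqref{eq:criterion} and the failure of Types 1
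and~2, we have $\Out(u)\not\subseteq X_e$ and $\In(v)\not\subseteq Y_f$. In
particular $e,f\ne\bot$. Suppose $e\in Y_f\setminus\{f\}$. Inside $X_e$, the arc
$e$ reaches a vertex of $\In(v)\setminus Y_f$. This walk leaves $Y_f$ through
$f$, so $f\in X_e$ and the pair has Type 3. Therefore
$e\notin Y_f\setminus\{f\}$.

Let $P$ be a path from $u$ to $v$ in $D-f$. By (D3), it lies in
$Y_f\setminus\{f\}$. It therefore avoids $e$, and so it also lies in
$X_e\setminus\{e\}$. Let $g$ be an arc of $P$.

Suppose $v\in\bX_g$. Then $e\in X_e\subseteq\bX_g$ by the choice of $e$. Since
$g\in X_e$, property (C2) puts $e$ and $g$ in one class, with $e$ before $g$.
Hence $e\in Y_g\subseteq Y_f\setminus\{f\}$, a contradiction. The mirror argument
shows that $f\notin X_e\setminus\{e\}$ and then that $u\notin\bY_g$.
\end{proof}

\begin{claim}\label{clm:complete}
Under the hypotheses of Claim~\ref{clm:path}, $u$ reaches $v$ in the link graph.
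\end{claim}

\begin{proof}
Take the path $P$ from Claim~\ref{clm:path}, and write $P[x,y]$ for its part from
element $x$ to element $y$. Call an element $y$ of $P$ \emph{exposed} if no arc
$g$ strictly before $y$ has $P[g,y]\subseteq\bX_g$. The vertex $v$ is exposed. We
first pick a sequence of exposed elements, and then turn it into a sequence of
links.

\emph{Choosing the sequence.}
Let $y\ne u$ be exposed. If $y$ is a vertex, let $a$ be the arc just before it.
If $y$ is an arc, let $a$ be the earliest element with $P[a,y]\subseteq\bY_y$. In
that case $a$ is an arc with tail outside $\bY_y$, by (D1) and because
$u\notin\bY_y$. Define the predecessor $x$ of $y$ as follows.
\begin{itemize}
\item If $a=y$, let $x$ be the tail of $y$. It is exposed, since a set $\bX_g$
  containing $x$ also contains $y$.
\item Otherwise, let $x$ be the earliest arc with $P[x,a]\subseteq\bX_x$. Such an
  arc exists, because $a$ qualifies. It is exposed, since $P[g,x]\subseteq\bX_g$
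  would give $P[g,a]\subseteq\bX_g$ by (C3).
\end{itemize}
Taking predecessors from $v$ gives exposed elements $u=y_0,y_1,\dots,y_t=v$, with
associated arcs $a_1,\dots,a_t$. No two consecutive $y_i$ are both vertices.

\emph{Crossing one class.}
Let $y_i$ be an arc, with class $C=\{e_1,\dots,e_k\}$. Then
$P[a_i,y_i]\subseteq Y_{e_k}$ and $P[y_i,a_{i+1}]\subseteq X_{e_1}$. We find a
link $\alpha_i\to\beta_i$ between end arcs of $C$ such that $a_i$ feeds
$\alpha_i$ and $a_{i+1}\in X_{\beta_i}$. If $a_i\in Y_{e_1}$, take
$\alpha_i=\beta_i=e_1$. If $a_{i+1}\in X_{e_k}$, take $\alpha_i=\beta_i=e_k$.
Otherwise take $\alpha_i=e_k$ and $\beta_i=e_1$. By \eqref{eq:inside}, we must
then show that $e_k$ reaches $e_1$ inside $Z_C$.

Since $a_i\in Z_C\setminus Y_{e_1}$, property (C1) gives
$a_i\in X_{e_1}\setminus\{e_1\}$. Its tail $p$ is therefore in $X_{e_1}$. As
$p\notin Y_{e_k}$, property (C1) gives $p\in X_{e_k}$. So $e_k$ reaches $p$, and
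then $a_{i+1}$, inside $Z_C$. The arc $a_{i+1}$ and its tail lie in
$Z_C\setminus X_{e_k}\subseteq Y_{e_k}$.

Next, $e_k$ does not lie on $P[a_{i+1},y_{i+1}]$. If it did, then $y_{i+1}$ would
be an arc, because $e_k\ne a_{i+1}$. We would get
$Y_{e_k}\subseteq\bY_{y_{i+1}}$, although the tail of $a_{i+1}$ lies in the first
set and not in the second. By (D1), it follows that
$P[a_{i+1},y_{i+1}]\subseteq Y_{e_k}$. Since $y_{i+1}$ is exposed, this part of
$P$ contains an element outside $X_{e_1}$. That element lies in $Y_{e_1}$ by
(C1), so it reaches $e_1$ inside $Z_C$, as required.

\emph{Joining consecutive elements.}
If $y_i$ is a vertex, it is the tail of $a_{i+1}$, so $y_i\to\alpha_{i+1}$ is a
link (L1). If $y_{i+1}$ is a vertex, it lies outside $\bX_{y_i}$ because it is
exposed, so $\beta_i\to y_{i+1}$ is a link (L2).

Now let both be arcs. The arc $a_{i+1}\in X_{\beta_i}$ feeds $\alpha_{i+1}$. If
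their classes agree, then $\beta_i\to\alpha_{i+1}$ is a link by
\eqref{eq:inside}. If the classes differ, it is a link (L3), provided that
$\alpha_{i+1}\notin\bX_{y_i}$. Suppose this fails. Then $y_{i+1}\in\bX_{y_i}$ by
(C3). As $y_{i+1}$ is exposed, $P[a_{i+1},y_{i+1}]$ leaves $\bX_{y_i}$ and enters
it again. It enters at the first arc $g$ of the class of $y_i$. Then
$g\in\bY_{y_{i+1}}$ and $y_{i+1}\in X_g$, which contradicts (C2).
\end{proof}

\subsection{The Compressed Network}

The link graph may have quadratically many links. We represent them with
$\tO(|A|)$ arcs.

\begin{proof}[Proof of Lemma~\ref{lem:network}]
Use Claim~\ref{clm:range} to write the relation ``$a$ feeds $y$'' as a union of
products $I\times J$ of total size $\tO(|A|)$. This represents the links (L1).

For elements $s,s'$, define
\[
  \Seg(s,s')=\{x:\ x\text{ is an end arc},\ s\in X_x,\ s'\notin\bX_x\}.
\]
Given $\tO(|A|)$ pairs $(s,s')$, each with a target node, one application of
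Claim~\ref{clm:range} connects every set $\Seg(s,s')$ to its target. For (L2),
connect $\Seg(a,q)$ to $q$ for each arc $a$ with head $q$.

For (L3), consider one product $I\times J$. We must connect an end arc $x$ to
$y\in J$ whenever $X_x$ meets $I$ and $y\notin\bX_x$. There are two kinds of $x$.
\begin{itemize}
\item \emph{Those with $I\not\subseteq\bX_x$.} Let $a^-$ and $a^+$ be the first
  and last members of $I$ in the preorder of the dominator tree. Since $\bX_x$ is
  an interval, these $x$ form the union of the sets $\Seg(a,a^-)$ and
  $\Seg(a,a^+)$ over $a\in I$. Connect all of them to a new node, and connect
  that node to $J$.

  Every pair $(x,y)$ connected in this way is a link. This is clear if
  $y\notin\bX_x$. Otherwise, a walk inside $Y_y$ from an arc of $I\setminus\bX_x$
  to $y$ passes through the first arc of the class of $x$. By (C2), $x$ and $y$
  are in the same class. Since $X_x$ meets $I\subseteq Y_y$, statement
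  \eqref{eq:inside} applies.

\item \emph{Those with $I\subseteq\bX_x$.} Among the classes whose set $\bX$
  contains $I$, let $C=\{e_1,\dots,e_k\}$ have the smallest one. If there is no
  such class, there is no $x$ of this kind. Choose $a^*\in I$, inside $X_{e_k}$
  if possible. Every $x$ of this kind has $a^*\in X_x$. For $x\in C$, this holds
  by the choice of $a^*$. For $x\notin C$, we have $\bX_x\supsetneq X_{e_1}$, so
  $x\notin X_{e_1}$ by (C3). As $X_x$ meets $X_{e_1}$, it contains $X_{e_1}$. It
  therefore suffices to connect $\Seg(a^*,y)$ to $y$ for each $y\in J$. All these
  pairs are links (L3).
\end{itemize}
This uses $O(|I|+|J|)$ sets $\Seg$ per product, and $\tO(|A|)$ in total.

For (L4), consider a class $e_1,\dots,e_k$ with $k\ge2$. The link $e_1\to e_k$ is
present by \eqref{eq:inside}. To decide whether $e_k\to e_1$ is a link, (D3) and
(D4) show that it is enough to test at most two arcs $g$. They are the parent of
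$e_1$ in the family $\{X_e\}$ and the parent of $e_k$ in the family $\{Y_e\}$.
Since $e_1$ reaches $e_k$ in $D-g$, each test asks whether the head of $e_k$ and
the tail of $e_1$ are strongly connected in $D-g$. Georgiadis, Italiano, and
Parotsidis~\cite{GIP20} show that, after deterministic linear-time preprocessing
of a strongly connected digraph, one can decide in constant time whether two
given vertices remain strongly connected when a given arc is deleted.

Let $N$ be the union of the compressed link graph and the network of
Claim~\ref{clm:types}, sharing only the nodes of $V$. It is built in $\tO(|A|)$
time. If $u\Rightarrow v$, then $u$ reaches $v$ in $N$ by Claims~\ref{clm:types}
and~\ref{clm:complete}. Conversely, split a path from $u$ to $v$ in $N$ at its
nodes in $V$. By Claims~\ref{clm:types} and~\ref{clm:sound}, the ends of each
piece are related by $\Rightarrow$. Transitivity gives $u\Rightarrow v$.
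\end{proof}

\end{document}
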